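\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\BA{\mathbb{A}} \def\BC{\mathbb{C}} \def\BN{\mathbb{N}}
\def\BP{\mathbb{P}} \def\BZ{\mathbb{Z}}
\def\CA{\mathcal{A}} \def\CB{\mathcal{B}} \def\CF{\mathcal{F}}
\def\CN{\mathcal{N}} \def\CO{\mathcal{O}} \def\CP{\mathcal{P}}
\def\CU{\mathcal{U}} \def\CW{\mathcal{W}}
\def\bd{\mathbf{d}} \def\be{\mathbf{e}} \def\bn{\mathbf{n}}
\def\fc{\mathfrak{c}} \def\fd{\mathfrak{d}}
\def\oZ{\mathring{Z}}
\def\Bun{\mathrm{Bun}} \def\Spec{\operatorname{Spec}}
\def\res{\mathrm{res}} \def\Iw{\mathrm{Iw}}

\begin{document}

\title{Uhlenbeck spaces are Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a simply-laced simple group $G$, we identify the Uhlenbeck spaces of framed $G$-instantons on $\BC^2/\BZ_\ell$ with Coulomb branches of affine quiver gauge theories. This was conjectured by Braverman-Finkelberg-Nakajima and known in type $A$. In particular, we (1) show that these spaces are irreducible and normal, (2) prove the monopole formula for the $K$-theoretic instanton partition function, including types $E_6,E_7,E_8$, and (3) prove the conjecture of Braverman-Finkelberg that simply-laced affine zastava spaces are normal and Gorenstein, with rational singularities. The main step comes from the loop-nilpotent cohomological Hall algebra: the Kac polynomials of the affine quiver determine the generators of all the coordinate rings involved.
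\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Fix a simple, simply connected, simply-laced complex group $G$. Let $Q$ be an orientation of its affine Dynkin diagram, with vertex set $I\ni 0$ and minimal imaginary root $\delta$. We assume $G\neq SL_2$, so that $Q$ has no double edge. For $SL_2$ the results are known.

Two kinds of affine varieties are attached to these data. The first are the Uhlenbeck partial compactifications of moduli spaces of framed $G$-bundles on the plane \cite{BFG}. They have parabolic versions, the \emph{affine zastava spaces}, and orbifold versions, the \emph{slices in the double affine Grassmannian} \cite{BF1}. In type $E$ they have no ADHM description. The second are the Coulomb branches of $Q$, as defined in \cite{BFN1}.

The mirror symmetry of \cite{IS} predicts that the two kinds agree; see \cite{CFHM,BFN2} for precise forms of the prediction. We prove the following.

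\begin{itemize}[leftmargin=*]
\item Affine zastava spaces are the spectra of the positive halves of Coulomb branch algebras, and have rational Gorenstein singularities.
\item The Uhlenbeck space of the plane is the Coulomb branch with framing of level one. We give generators and a character formula for its coordinate ring.
\item At every level, the slices in the double affine Grassmannian are irreducible and are Coulomb branches.
\end{itemize}

\subsection{Zastava spaces}

For $\bd\in\BN^I$, let $Z^{\bd}$ be the affine zastava space, and let $\CA^+_{\bd}$ be the algebra generated by the positive dressed fundamental monopole operators. Both are recalled below. Write $(\cdot,\cdot)$ for the Cartan form, and $(q)_{\bn}=\prod_{i}\prod_{k=1}^{n_i}(1-q^k)$.

\begin{theorem}\label{thm:zastava}
We have $Z^{\bd}\cong\Spec\CA^+_{\bd}$. This variety is normal and Gorenstein, with rational singularities. The character of its coordinate ring is
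\begin{equation}\label{eq:fermionic}
\sum_{\bd\geq\bn^1\geq\bn^2\geq\dots}\frac1{(q)_{\bd-\bn^1}}\prod_{k\geq1}\frac{x^{\bn^k}q^{(\bn^k,\bn^k)/2}}{(q)_{\bn^k-\bn^{k+1}}}
\end{equation}
where the sum is over chains in $\BN^I$ which are eventually $0$.
\end{theorem}

The idea of the proof is taken from Jindal-Negu\c{t} \cite{JN}. They show that a single algebra, the loop-nilpotent cohomological Hall algebra, is generated by elements which map to the fundamental monopole operators for all $\bd$ at once. It is supercommutative at $\hbar=0$, and its size is given by the Kac polynomials of $Q$.

For an affine quiver, the Kac polynomials count the roots of the affine Lie algebra, together with one extra class in each degree $k\delta$. We match the roots with the Taylor coefficients of a based map, and the extra classes with the moments of the positions of instantons. These functions become algebraically independent as $\bd\to\infty$. A dimension count then shows that they generate in the limit, and therefore for every $\bd$.

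\subsection{Uhlenbeck spaces}

Let $\Bun^a$ be the moduli space of $G$-bundles on $\BP^2$ with instanton number $a$, trivialized on the line at infinity. Let $\CU^a\supset\Bun^a$ be the Uhlenbeck space. For a dominant affine weight $\lambda=\sum\lambda_i\varpi_i$, let $\CA_{\bd,\lambda}$ be the Coulomb branch algebra with gauge dimensions $d_i$ and framing dimensions $\lambda_i$.

\begin{theorem}\label{thm:uhlenbeck}
We have $\CO(\CU^a)=\CO(\Bun^a)\cong\CA_{a\delta,\varpi_0}$. This ring is generated by the moments and by the Taylor coefficients of the transition matrix, both defined in Subsection \ref{sub:uhl}.
\end{theorem}

Let $\eta$ run over the $I$-tuples of weakly decreasing integer sequences $\eta_i$ of lengths $a\delta_i$. Let $\mathbf m_k(\eta)\in\BN^I$ count the entries equal to $k$, and put
$$
\Delta(\eta)=\frac12\sum_{b}|\eta_{0b}|+\frac12\sum_{i\to j}\sum_{b,b'}|\eta_{ib}-\eta_{jb'}|-\sum_i\sum_{b<b'}|\eta_{ib}-\eta_{ib'}|
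$$
The next formula was proposed in \cite{CFHM}.

\begin{corollary}\label{cor:monopole}
Let $t_1,t_2$ be the weights of the coordinates of the plane. Put $x_i=e^{\alpha_i}$ for $i\neq0$, and define $x_0$ by $x^\delta=(t_2/t_1)^{1/2}$. Then
$$
\operatorname{ch}\CO(\CU^a)=\sum_\eta\frac{(t_1t_2)^{\Delta(\eta)}\prod_{i,b}x_i^{\eta_{ib}}}{\prod_{k\in\BZ}(t_1t_2)_{\mathbf m_k(\eta)}}
$$
\end{corollary}

\subsection{The double affine Grassmannian}

Let $\mu$ be a dominant affine weight of level $\ell\geq1$. We view its finite part $\bar\mu$ as an element of the Cartan subalgebra of $G$, and put $\zeta=e^{2\pi i/\ell}$. Let $\kappa$ be the automorphism of $\CU^a$ which rotates the plane by $(X,Y)\mapsto(\zeta^{-1}X,\zeta Y)$ and changes the framing by $\exp(2\pi i\bar\mu/\ell)$.

If a bundle is fixed by $\kappa$, the rotation has a unique lift to it which acts on the framing by this element. The lift acts on the fiber at the origin. For a dominant $\lambda$ with $\bd=\lambda-\mu\in\BN^I$, let
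$$
\Bun^\lambda_\mu\subset(\Bun^a)^\kappa,\qquad a=(\mu,\bd)+\frac{(\bd,\bd)}2
$$
be the locus where the action at the origin is conjugate to $\exp(2\pi i\bar\lambda/\ell)$. Its reduced closure $\CW^\lambda_\mu\subset\CU^a$ is the slice of \cite{BF1}.

\begin{theorem}\label{thm:slices}
The varieties $\Bun^\lambda_\mu$ are non-empty and connected, and they are all the connected components of $\bigsqcup_a(\Bun^a)^\kappa$. Moreover,
$$
\CW^\lambda_\mu\cong\Spec\CA_{\lambda-\mu,\lambda}
$$
In particular, $\CW^\lambda_\mu$ is normal and has symplectic singularities.
\end{theorem}

\subsection{Relation to other work}

The finite type analogues of our theorems are in \cite{BF2,BFN2}. In affine type $A$, quiver descriptions are available, and the results are due to \cite{FR,BF2} for zastava spaces and to \cite{NT} for slices. Normality of $\CU^a$ for orthogonal groups was proved in \cite{Ch}. To our knowledge, the remaining cases were open. The statements on the singularities and the character of $Z^{\bd}$ were conjectured in \cite{BF2}.

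The closest earlier result in general affine type is the comparison of unframed Coulomb branches with open subsets of $Z^{\bd}$ in \cite[Section 3]{BFN2}, which leaves normality open. Our Proposition \ref{prop:inclusion} follows that argument.

Muthiah-Weekes used fundamental monopole operators to construct closed embeddings of Coulomb branches \cite{MW1}. Independently of \cite{JN}, they also obtained Hua's formula from the monopole formula as $\bd\to\infty$ \cite{MW2}. Thus Subsection \ref{sub:kac} is not new. What is new is its comparison with functions on moduli spaces of bundles.

The gluing of two charts in Section \ref{sec:conics} is modeled on \cite{BFN2,Tel}. Lemma \ref{lem:local} is a variant of the formula for the Cartan involution in \cite{BDF}. We do not treat non-simply-laced groups or non-dominant $\mu$.

\section{Monopole operators}\label{sec:monopoles}

We recall Coulomb branch algebras with $\hbar$ and all masses equal to zero, and we bound the size of their positive halves.

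\subsection{Conventions}

We identify $\bd\in\BN^I$ with $\sum d_i\alpha_i$, and write $|\bd|=\sum d_i$. A bar denotes the finite part, so $\bar\delta=0$. Roots are identified with coroots. Let $B,B_-\subset G$ be opposite Borel subgroups, with unipotent radicals $N,N_-$ and intersection $T$. Let $h^\vee=|\delta|$ be the Coxeter number.

Consider variables $w_{ia},c_{ia}$ for $i\in I$ and $1\leq a\leq d_i$. They are permuted by $S_{\bd}=\prod S_{d_i}$, and bigraded by
$$
\deg w_{ia}=(0,1),\qquad\deg c_{ia}=(\alpha_i,1)
$$
The ring $\Lambda_{\bd}=\BC[w]^{S_{\bd}}$ consists of the functions on the space $\BA^{\bd}$ of colored divisors $\sum\alpha_i[w_{ia}]$. Put $P_i(z)=\prod_a(z-w_{ia})$.

\subsection{Coulomb branches}

Let $0\leq\bn\leq\bd$, and let $A=(A_i)$ run over the collections of subsets $A_i\subset\{1,\dots,d_i\}$ of sizes $n_i$. A \emph{dressing} is an $S_{\bd}$-equivariant family $g=(g_A)$ of polynomials in $w$. Dressings form a ring, generated over $\Lambda_{\bd}$ by the power sums of the variables of each color in $A$. Set
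\begin{equation}\label{eq:monopole}
E_{\bn,g}=\sum_Ag_A\,\frac{\prod_i\prod_{a\neq b\in A_i}(w_{ia}-w_{ib})}{\prod_{i\to j}\prod_{a\in A_i,b\in A_j}(w_{ia}-w_{jb})}\prod_i\prod_{a\in A_i}c_{ia}
\end{equation}
The element $E_{\bn}=E_{\bn,1}$ has bidegree $(\bn,(\bn,\bn)/2)$. Let $\CA^+_{\bd}$ be the $\Lambda_{\bd}$-algebra generated by the $E_{\bn,g}$, and let $\CA_{\bd}=\CA^+_{\bd}[E_{\bd}^{-1}]$.

Given a dominant $\lambda$, define $c'_{ia}$ by
\begin{equation}\label{eq:gluing}
c_{ia}c'_{ia}=w_{ia}^{\lambda_i}\,\frac{\prod_{j\text{ adjacent to }i}P_j(w_{ia})}{\prod_{b\neq a}(w_{ia}-w_{ib})^2}
\end{equation}
Replacing $c$ by $c'$ gives elements $F_{\bn,g}$ and algebras $\CA^-_{\bd}\subset\CA'_{\bd}=\CA^-_{\bd}[F_{\bd}^{-1}]$. The substitution
$$
c_{ia}=\frac{\prod_{i\to j}P_j(w_{ia})}{\prod_{b\neq a}(w_{ia}-w_{ib})}\,D_{ia}
$$
turns $E_{\bn,g}$ and $F_{\bn,g}$, up to sign, into the usual dressed fundamental monopole operators. These generate the Coulomb branch algebra \cite{BFN1,W1}, so
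$$
\CA_{\bd,\lambda}\text{ is generated by }\CA^+_{\bd}\text{ and }\CA^-_{\bd}
$$

Passing to complements of subsets shows that $E_{\bd}F_{\bn,g}$ has the form $E_{\bd-\bn,g'}$, and that $E_{\bd}F_{\bd}=\pm\prod w_{ia}^{\lambda_i}$. Hence inverting $E_{\bd}$ or $F_{\bd}$ in $\CA_{\bd,\lambda}$ gives $\CA_{\bd}$ or $\CA'_{\bd}$ respectively, and $\CA_{\bd,0}=\CA_{\bd}$. We use three facts from \cite[Sections 5 and 6]{BFN1}.

\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item $\CA_{\bd,\lambda}$ is a finitely generated normal domain, free over $\Lambda_{\bd}$.

\item It is closed under the Poisson bracket given by $\{w_{ia},D_{ia}\}=D_{ia}$, with all other pairs of the variables $w,D$ commuting. The bracket is non-degenerate on the smooth locus. By \cite{W2,Bel} the singularities are symplectic, hence canonical.

\item Order the monomials $c^\eta$ lexicographically. Let $\eta\geq0$ be weakly decreasing in each color, with stabilizer $S_\eta$, and put $n_i^k=\#\{a:\eta_{ia}\geq k\}$. Let $r_\eta(w)c^\eta$ be the leading term of $\prod_{k\geq1}E_{\bn^k}$. If $c^\eta$ is the leading monomial of an element of $\CA_{\bd}$, then its coefficient lies in $r_\eta\cdot\BC[w]^{S_\eta}$.
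\end{enumerate}

Property (C3) plays the role of the divisibility conditions of \cite{JN}.

All these algebras \emph{factorize}. Let $\bd=\bd'+\bd''$, and change base to the open subset of $\BA^{\bd'}\times\BA^{\bd''}$ where the two supports are disjoint. Then $\CA^+_{\bd}$ becomes $\CA^+_{\bd'}\otimes\CA^+_{\bd''}$, and likewise for $\CA_{\bd}$ and $\CA_{\bd,\lambda}$. Indeed, the ring of dressings splits into a product over the decompositions $\bn=\bn'+\bn''$. The factors in \eqref{eq:monopole} and \eqref{eq:gluing} which involve both groups of variables are units, and can be absorbed into dressings.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\CA^+_{\bd}=\CA_{\bd}\cap\BC(w)[c]$, and its character is \eqref{eq:fermionic}.
\item $\CA^+_{\bd}$ is a normal Poisson algebra, and $\CA^+_{\bd}/(E_{\bd})$ has no $\Lambda_{\bd}$-torsion.
\item $\CA_{\bd,\lambda}=\CA_{\bd}\cap\CA'_{\bd}$.
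\end{enumerate}
\end{lemma}

\begin{proof}
The leading coefficients of the products $\prod_kE_{\bn^k,g_k}$ span $r_\eta\BC[w]^{S_\eta}$ over $\Lambda_{\bd}$. By (C3), any element of $\CA_{\bd}\cap\BC(w)[c]$ can therefore be reduced to zero by subtracting $\Lambda_{\bd}$-multiples of such products. This proves (a), since \eqref{eq:fermionic} is the sum of the characters of the spaces $r_\eta c^\eta\BC[w]^{S_\eta}$.

By (a), $\CA^+_{\bd}$ is an intersection of normal Poisson algebras, and $\CA^+_{\bd}/(E_{\bd})$ embeds in $\BC(w)[c]/(\prod c_{ia})$. This gives (b).

For (c), normality reduces us to showing that $\{E_{\bd}=F_{\bd}=0\}$ contains no divisor. By flatness, such a divisor would dominate some $\{w_{ia}=0\}\subset\BA^{\bd}$ with $\lambda_i>0$. Near the generic point of the latter, factorization identifies the locus with $\{c=c'=0\}$ in the surface $cc'=w^{\lambda_i}$, times the other factors. This has codimension $2$.
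\end{proof}

\subsection{Kac polynomials}\label{sub:kac}

For $\bd'\geq\bd$, set the extra variables $c$ equal to zero, and then the extra variables $w$. By \eqref{eq:monopole}, this defines a \emph{surjective} bigraded homomorphism
\begin{equation}\label{eq:res}
\res:\CA^+_{\bd'}\twoheadrightarrow\CA^+_{\bd}
\end{equation}

Let $b$ run over a basis of root vectors of the negative nilpotent subalgebra of the affine Lie algebra, with $b$ of weight $-\beta_b$. Let $\CP$ be the polynomial ring on symbols
$$
p_{i,k},\quad\nu_{b,k},\quad h_{m,k}\qquad(i\in I,\ k\geq1,\ m\geq0)
$$
of bidegrees $(0,k)$, $(\beta_b,k)$ and $(k\delta,m)$ respectively. Its homogeneous components are finite-dimensional.

\begin{proposition}\label{prop:count}
In every bidegree, $\dim\CA^+_{\bd}\leq\dim\CP$.
\end{proposition}

\begin{proof}
Hua's formula \cite{Hua} for the Kac polynomials $A_{\bn}$ reads
$$
\sum_{\bn^1\geq\bn^2\geq\dots}\ \prod_{k\geq1}\frac{x^{\bn^k}q^{(\bn^k,\bn^k)/2}}{(q)_{\bn^k-\bn^{k+1}}}=\operatorname{Exp}\left(\frac q{1-q}\sum_{\bn\neq0}A_{\bn}(q^{-1})x^{\bn}\right)
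$$
For an affine quiver, $A_{\bn}=1$ for real roots, $A_{k\delta}(q)=q+|I|-1$, and $A_{\bn}=0$ otherwise. The root $k\delta$ has multiplicity $|I|-1$, so the right-hand side is the character of $\BC[\nu_{b,k},h_{m,k}]$. The remaining factor $1/(q)_{\bd-\bn^1}$ in \eqref{eq:fermionic} is bounded coefficientwise by the character of $\BC[p_{i,k}]$.
\end{proof}

\section{Zastava spaces}\label{sec:zastava}

We realize the generators of $\CP$ as functions on $Z^{\bd}$, and prove Theorem \ref{thm:zastava}. In this section the plane has coordinates $(z,Y)$.

\subsection{Uhlenbeck spaces}\label{sub:uhl}

A framed bundle may be viewed on any smooth compactification of $\BA^2$ with simple normal crossings boundary, as a bundle trivialized along the boundary. This is because a bundle which is trivial on a $(-1)$-curve descends to the blow-down. We recall the following properties of $\CU^a$ from \cite{BFG}.

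\begin{enumerate}[label=(U\arabic*),leftmargin=*]
\item $\CU^a=\bigsqcup_k\Bun^{a-k}\times\operatorname{Sym}^k\BA^2$ is a reduced affine variety. The open subset $\Bun^a$ is dense, smooth and irreducible of dimension $2ah^\vee$. The ring $\CO(\CU^a)$ has non-negative weights for the scaling of either coordinate.

\item Each linear form $f=uz+vY\neq0$ has a monic \emph{jumping polynomial} $J_f$ of degree $a$, with coefficients in $\CO(\CU^a)$. At a bundle, it defines the divisor of those lines $f=\text{const}$ on which the bundle is non-trivial. Adding a point $x$ to the zero-cycle adds the root $f(x)$. The $n$-th power sum of the roots has the form
$$
\sum_{m+k=n}\binom nm u^mv^kh_{m,k},\qquad h_{m,k}\in\CO(\CU^a)
$$
We call the $h_{m,k}$ \emph{moments}. Adding the point $(z,Y)$ adds $z^mY^k$ to $h_{m,k}$.

\item The framing extends along the non-jumping lines $Y=\text{const}$ to a rational trivialization $\sigma_h$. It extends along the lines of the other coordinate pencil to a rational trivialization $\sigma_v$. The \emph{transition matrix} $\Psi(z,Y)\in G(\BC(z,Y))$ is defined by $\sigma_v=\sigma_h\Psi$. It is regular at $(\infty,\infty)$, and it determines the framed bundle. In any representation, the coefficients of its expansion in $z^{-1}$ have entries in $\CO(\CU^a)[Y,J_Y(Y)^{-1}]$.
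\end{enumerate}

The regularity statements in (U2) and (U3) hold because $\CU^a$ maps, for each pair of directions, to the space of based quasi-maps into the thick affine Grassmannian.

\subsection{Based maps}

Consider the groups
$$
\Iw=\{g\in G[Y]:g(0)\in B\},\qquad\CN=\{g\in G[[Y^{-1}]]:g(\infty)\in N_-\}
$$
The Kashiwara flag scheme $\CB=G((Y^{-1}))/\Iw$ classifies bundles on $\BP^1_Y$ with a $B$-reduction at $0$ and a formal trivialization at $\infty$. Its open cell is $\CN$, and its Pl\"ucker embedding is closed.

Let $\oZ^{\bd}$ be the space of maps $\varphi:\BP^1_z\to\CB$ of degree $\bd$ which send $\infty$ to $1$. Such a map is determined by its generic value $U(z)\in\CN(\BC(z))$, with $U(\infty)=1$. Its colored divisor is the pull-back of the Schubert divisors, and is given by monic polynomials $P_i(z)$. A based quasi-map is a based map together with an effective colored divisor, the \emph{defect}, which is included in the $P_i$.

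The space $Z^{\bd}$ is the closure of $\oZ^{\bd}$ in the product of $\CU^{d_0}$ with the space of based quasi-maps. The coefficients of the $P_i$, and the Taylor coefficients of $U$ at $z=\infty$, are regular on it. We use the following results of \cite{BFG}.

\begin{enumerate}[label=(Z\arabic*),leftmargin=*]
\item $\oZ^{\bd}$ is smooth and irreducible of dimension $2|\bd|$. It classifies framed bundles on $\BP^1_z\times\BP^1_Y$, of instanton number $d_0$, with a $B$-reduction along $Y=0$ which is standard at $z=\infty$. The rational trivialization $\sigma=\sigma_hU$ lies in this reduction. The section $\sigma\prod_i\bar\alpha_i(P_i(z))$ trivializes the associated $T$-bundle over $\BA^1_z$.

\item The points of $Z^{\bd}$ are the triples $(\varphi,\fd,\fc)$, where
$$
\varphi\in\oZ^{\bd'},\quad\fd\in\BA^{\bd''},\quad\fc\in\operatorname{Sym}^k\{Y\neq0\},\qquad\bd=\bd'+\bd''+k\delta
$$
The quasi-map of a triple is $\varphi$ with defect $\fd+\delta\cdot z(\fc)$. Its image in $\CU^{d_0}$ consists of the bundle of $\varphi$, the cycle $\fc$, and the color $0$ part of $\fd$ placed on $Y=0$.

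\item Over pairs of colored divisors with disjoint supports, $\oZ^{\bd'+\bd''}$ is isomorphic to $\oZ^{\bd'}\times\oZ^{\bd''}$. The same holds for the normalizations of the spaces $Z$. These isomorphisms preserve the \emph{local cosets} $\CN(\CO_w)U$, where $\CO_w=\BC[[z-w]]$.
\end{enumerate}

\subsection{Injection to the Coulomb branch algebra}

Let $f_i$ be the Chevalley generators of $\operatorname{Lie}\CN$. A point of $\oZ^{\alpha_i}$ has the form $U=\exp(cf_i/(z-w))$ with $c\neq0$. By (Z3), a based map with distinct $w_{ia}$ is given by its local cosets
\begin{equation}\label{eq:coset}
\CN(\CO_{w_{ia}})\exp\left(\frac{c_{ia}f_i}{z-w_{ia}}\right),\qquad c_{ia}\in\BC^*
\end{equation}
We thus obtain $\CO(\oZ^{\bd})\subset\BC(w)[c^{\pm1}]^{S_{\bd}}$. The first degree in our bigrading is the weight under $T$ and the scaling of $Y$. The second is the weight under the scaling of $z$.

\begin{proposition}\label{prop:inclusion}
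We have $\CO(\oZ^{\bd})\subset\CA_{\bd}$ and $\CO(Z^{\bd})\subset\CA^+_{\bd}$.
\end{proposition}

\begin{proof}
Since $\CA_{\bd}$ is free over $\Lambda_{\bd}$, the first inclusion may be checked in codimension one on $\BA^{\bd}$. Factorization on both sides reduces it to $|\bd|\leq2$. Maps of such degree land in the flag variety of a Levi subgroup of rank at most $2$. There are two non-trivial cases.

\begin{itemize}[leftmargin=*]
\item If $\bd=2\alpha_i$, a based map is a rational function $\frac{c_1}{z-w_1}+\frac{c_2}{z-w_2}$ of degree $2$. The coefficients of its numerator are of the form $E_{\alpha_i,g}$, and its resultant is $\pm E_{\bd}$.
\item If $\bd=\alpha_i+\alpha_j$ with $i,j$ adjacent, a based map is a pair of orthogonal vectors $(z-w_1,c_1,e)$ and $(-e,-c_2,z-w_2)$ with $e\neq0$. Here $e=c_1c_2/(w_1-w_2)=\pm E_{\bd}$.
\end{itemize}

In both cases the coordinate ring lies in $\CA_{\bd}$.

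The Pl\"ucker coordinates have non-negative weights, and so do the functions in (U1). Hence $\CO(Z^{\alpha_i})=\BC[w,c]$. By (Z3), we get $\CO(Z^{\bd})\subset\BC(w)[c]$. The second inclusion now follows from Lemma \ref{lem:basic}(a).
\end{proof}

\subsection{Generators}

Define a bigraded homomorphism
$$
\Phi_{\bd}:\CP\to\CO(Z^{\bd})\subset\CA^+_{\bd}
$$
It sends $h_{m,k}$ to the moment of (U2), and is given on the other generators by
$$
p_{i,k}\mapsto\sum_aw_{ia}^k,\qquad\sum_{b,k}\nu_{b,k}z^{-k}\,b\mapsto\log U(z)
$$

\begin{proposition}\label{prop:generators}
The map $\Phi_{\bd}$ is onto $\CA^+_{\bd}$. In any fixed bidegree, it is bijective for $\bd$ large enough.
\end{proposition}

\begin{proof}
\emph{Step 1: $\res\circ\Phi_{\bd'}=\Phi_{\bd}$.} Take a point of $Z^{\bd'}$ with all $w_{ia}$ distinct, at which exactly the extra variables $c$ vanish. Its quasi-map consists of some $\varphi\in\oZ^{\bd}$ and a defect of a single color at each extra point. By (Z2), the point is a triple $(\varphi,\fd,\varnothing)$.

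The functions $\nu_{b,k}$ take the same values there as at $\varphi$. So do the $h_{m,k}$, because $k\geq1$ and the added points lie on $Y=0$. The $p_{i,k}$ differ by power sums of the extra variables $w$, which $\res$ sends to zero.

\emph{Step 2: $\bigcap_{\bd}\ker\Phi_{\bd}=0$.} We must show that the triples of (Z2), over all $\bd$, have dense image in $\Spec\CP$.

The $\nu_{b,k}$ are coordinates on the pro-unipotent group $K=\ker(\CN[[z^{-1}]]\to\CN)$. Consider the subgroup generated by the elements $\exp(cf_iz^{-k})$, for $k\geq1$, and their conjugates under products of the $\exp(c'f_j)$. Its elements are polynomial in $z^{-1}$ and $Y^{-1}$. They define based maps, because the thin affine flag variety is ind-projective. The closure of this subgroup has a Lie algebra which contains all $f_iz^{-k}$ and is stable under all $\operatorname{ad}f_j$. The closure is therefore $K$, so the values of the $\nu_{b,k}$ on based maps are dense.

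Now fix $\varphi$ and vary $\fc$. This adds $\sum_{(z,Y)\in\fc}z^mY^k$ to $h_{m,k}$, and leaves the $\nu_{b,k}$ unchanged. Any finitely many of these power sums are algebraically independent once $\fc$ is large, so we obtain a dense set of values of the $h_{m,k}$. Finally, fix $\varphi,\fc$ and vary $\fd$. This changes only the $p_{i,k}$, and gives a dense set of values for them.

\emph{Step 3.} Fix a bidegree. The kernels of the $\Phi_{\bd}$ form a decreasing family of subspaces of a finite-dimensional space, with zero intersection. Thus $\Phi_{\bd}$ is injective in this bidegree for large $\bd$. It is then bijective by Proposition \ref{prop:count}. Surjectivity for every $\bd$ follows from Step 1 and \eqref{eq:res}.
\end{proof}

We conclude that $\CO(Z^{\bd})=\CA^+_{\bd}$. By Lemma \ref{lem:basic}(b), $Z^{\bd}$ is normal, and every component of $\{E_{\bd}=0\}$ meets the locus where the $w_{ia}$ are distinct. On that locus, $E_{\bd}$ vanishes only at quasi-maps with a defect. Thus $E_{\bd}$ is invertible on $\oZ^{\bd}$, and
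\begin{equation}\label{eq:open}
\CO(\oZ^{\bd})=\CA_{\bd}
\end{equation}

\subsection{Singularities}

\begin{proof}[Proof of Theorem \ref{thm:zastava}]
Only the statement on rational Gorenstein singularities remains. Consider the form
$$
\Omega=E_{\bd}\bigwedge_{i,a}dw_{ia}\wedge d\log c_{ia}
$$
It generates the canonical sheaf on $\{E_{\bd}\neq0\}$ by (C2). Where the $w_{ia}$ are distinct, it is a unit multiple of $\bigwedge dw\wedge dc$. These two loci cover $Z^{\bd}$ up to codimension $2$, so $\Omega$ trivializes the canonical sheaf.

In this situation, the singularities are canonical exactly where $|\Omega|^2$ is locally integrable. Canonical singularities are rational, hence Cohen-Macaulay, and here Gorenstein. It therefore suffices to show that the non-canonical locus $\Sigma$ is empty.

We use induction on $|\bd|$. By (Z3), $\Sigma$ lies over the diagonal, where all the $w_{ia}$ equal their average $\bar w$. By (C2), $E_{\bd}$ vanishes on $\Sigma$. The locus $\Sigma$ is preserved by the local flows of vector fields, so the prime ideal $\mathfrak p$ of any of its components is Poisson.

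Write $\partial_A=\sum_{i}\sum_{a\in A_i}\partial/\partial w_{ia}$. For $f\in\Lambda_{\bd}$, we have $\{f,E_{\bn,g}\}=E_{\bn,g\partial_Af}$. Taking $f=\sum_a(w_{ia}-\bar w)^{k+1}\in\mathfrak p$ shows that $E_{\bn,g}\in\mathfrak p$ whenever $g_A$ is a multiple of $\sum_{a\in A_i}(w_{ia}-\bar w)^k$ with $k\geq1$. Consequently
\begin{equation}\label{eq:mod p}
E_{\bn,g}\equiv g(\bar w,\dots,\bar w)E_{\bn}\pmod{\mathfrak p}
\end{equation}

Suppose that $E_{\bn}\notin\mathfrak p$ for some $\bn\neq0$, and take $\bn$ maximal with this property. Then $\bn\neq\bd$. Let $g_A=\sum_i\sum_{a\in A_i}(w_{ia}-\bar w)$. By \eqref{eq:mod p}, both $E_{\bn,g}$ and $\{E_{\bn,g},E_{\bn}\}$ lie in $\mathfrak p$. Since $\partial_Ag_A=|\bn|-|\bn|^2/|\bd|$, the difference
$$
\{E_{\bn,g},E_{\bn}\}-\left(|\bn|-\frac{|\bn|^2}{|\bd|}\right)E_{\bn}^2
$$
involves only monomials $\prod_Ac\,\prod_{A'}c$ with $A\neq A'$. The reduction in the proof of Lemma \ref{lem:basic} writes it as a sum of products $E_{\bn',g'}E_{2\bn-\bn',g''}$ with $\bn'>\bn$. These lie in $\mathfrak p$, by maximality and \eqref{eq:mod p}. Hence $E_{\bn}^2\in\mathfrak p$, a contradiction.

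Translation of the $w_{ia}$ gives $Z^{\bd}=\BA^1\times Z'$, with coordinate $\bar w$ on the first factor. The sum of the degrees in our bigrading makes $Z'$ a cone. We have just shown that $Z'$ is canonical away from its vertex. The form $\Omega/d\bar w$ has positive weight, so its square integrals over successive shells around the vertex form a convergent geometric series. Thus the vertex is canonical as well. (This last step is the criterion of Flenner and Watanabe.)
\end{proof}

\section{Instantons on the plane}\label{sec:conics}

We cover $\Bun^a$, up to codimension $2$, by two copies of $\oZ^{a\delta}$, and show that they are glued by \eqref{eq:gluing}. The plane now has coordinates $(X,Y)$, and $z=XY$.

\subsection{The pencil of conics}

Let $S$ be the blow-up of $\BP^1_z\times\BP^1_Y$ at $(0,0)$. It compactifies the $(X,Y)$-plane. Its boundary consists of the fiber $z=\infty$ and two sections: $\Sigma_Y=\{Y=\infty\}$, and the strict transform $\Sigma_X$ of $\{Y=0\}$, on which $X=\infty$. The exceptional curve $L$ is the closure of the $X$-axis.

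Let $\CF\in\Bun^a$. Its framing gives a $B$-reduction along $\Sigma_X$ and a $B_-$-reduction along $\Sigma_Y$. On the generic fiber of $z$, the bundle is trivial and the two reductions are opposite, because this holds at $z=\infty$.

There are thus unique trivializations $\sigma,\sigma'$ on the generic fiber which lie in both reductions, such that $\sigma$ agrees with the framing modulo $N_-$ on $\Sigma_Y$, and $\sigma'$ agrees with it modulo $N$ on $\Sigma_X$. Define $U,H,U'$ by
$$
\sigma=\sigma_hU,\qquad\sigma'=\sigma H,\qquad\sigma'=\sigma_vU'
$$
Here $\sigma_h$ and $\sigma_v$ are the trivializations along the lines $Y=\text{const}$ and $X=\text{const}$. Over $z\neq\infty$, they are regular near $\Sigma_Y$ and $\Sigma_X$ respectively. The elements $U,H,U'$ are $\BC(z)$-points of
$$
\CN,\qquad T,\qquad\CN'=\{g\in G[[X^{-1}]]:g(\infty)\in N\}
$$
and they equal $1$ at $z=\infty$. They determine $\CF$, since $\Psi=UHU'^{-1}$. Exchanging $X$ with $Y$ and applying a Chevalley involution exchanges the roles of $U$ and $U'$. We call this operation \emph{the symmetry}.

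Over $z\neq0$, the bundle $\CF$ defines a map to $\CB$ with generic value $U$. For a positive real root $\beta=\gamma+k\delta$, put
$$
f_\beta=e_{-\gamma}Y^{-k},\qquad e_\beta=e_\gamma Y^k,\qquad e'_\beta=e_\gamma X^{-k}=z^{-k}e_\beta
$$

\begin{lemma}\label{lem:local}
Let $w\neq0$ and $\epsilon=z-w$. If $U\in\CN(\CO_w)\exp(cf_\beta/\epsilon)$ with $c\in\BC^*$, then $U'\in\CN'(\CO_w)\exp(c'e'_\beta/\epsilon)$, where
$$
cc'=w^k\lim_{z\to w}\frac{\epsilon^2}{\gamma(H(z))}\in\BC^*
$$
\end{lemma}

\begin{proof}
In the copy of $SL_2$ attached to $\beta$, we have
$$
\begin{pmatrix}1&0\\c/\epsilon&1\end{pmatrix}=\begin{pmatrix}\epsilon&-1/c\\c&0\end{pmatrix}b,\qquad b=\begin{pmatrix}1/\epsilon&1/c\\0&\epsilon\end{pmatrix}=\gamma^\vee(\epsilon^{-1})\exp\left(\frac{\epsilon e_\beta}c\right)
$$
Thus $Ub^{-1}$ is regular at $w$, and it represents the map $\Spec\CO_w\to\CB$. In other words, $\tau=\sigma b^{-1}$ is a regular trivialization of $\CF$ on $\Spec\CO_w\times\BA^1_Y$, and lies in the reduction along $\Sigma_X$.

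Near $\Sigma_X$ we may therefore write $\tau=\sigma_vut$, with $u\in\CN'(\CO_w)$ and $t\in T(\CO_w)$. Then $U'=utbH$. The $T$-component of $U'$ is trivial, so $H=t^{-1}\gamma^\vee(\epsilon)$ and
$$
U'=u\exp\left(\frac{\epsilon z^k}{c\,\gamma(H)}\,e'_\beta\right)
$$
The function $\gamma(H)$ has a double zero at $w$, and the lemma follows.
\end{proof}

\subsection{Gluing}

Let $V_Y\subset\Bun^a$ be the open set of bundles which are trivial on the line $Y=0$, and define $V_X$ likewise. The complement of $V_X\cup V_Y$ has codimension at least $2$. Indeed, by translation, its product with $\BA^2$ is the variety of bundles with one chosen jumping line in each coordinate direction. That variety is finite over $\Bun^a$.

By (Z1), a based map has degree in $\BZ\delta$ exactly when its $T$-bundle along $Y=0$ is trivial. In that case the $G$-bundle is trivial on this line, and the reduction is constant. Hence $\oZ^{a\delta}$ classifies framed bundles on the $(z,Y)$-plane which are trivial on $Y=0$. Pulling back to $S$ gives an isomorphism $\oZ^{a\delta}\cong V_Y$. It preserves $U$, and (Z1) gives
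\begin{equation}\label{eq:H}
H(z)=\prod_i\bar\alpha_i(P_i(z))
\end{equation}

\begin{proposition}\label{prop:level one}
We have $\CO(\Bun^a)=\CA_{a\delta,\varpi_0}$.
\end{proposition}

\begin{proof}
By \eqref{eq:open}, $\CO(V_Y)=\CA_{a\delta}$ in the coordinates $(w,c)$ given by the local cosets of $U$. By the symmetry, $\CO(V_X)$ is the same algebra in the coordinates given by the local cosets of $U'$.

Apply Lemma \ref{lem:local} with $\beta=\alpha_i$ at a general point. By \eqref{eq:H}, we have $\gamma(H)=\prod_jP_j^{(\alpha_i,\alpha_j)}$. So the coordinates of $U'$ are $(w,c')$, where $c'$ is given by \eqref{eq:gluing} with $\lambda=\varpi_0$. Signs depending only on the color do not matter, since the algebras are $\BZ^I$-graded. Lemma \ref{lem:basic}(c) now gives
$$
\CO(\Bun^a)=\CO(V_Y)\cap\CO(V_X)=\CA_{a\delta}\cap\CA'_{a\delta}=\CA_{a\delta,\varpi_0}\qedhere
$$
\end{proof}

\subsection{Normality}

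\begin{proof}[Proof of Theorem \ref{thm:uhlenbeck}]
We return to the $(z,Y)$-plane, in which $\oZ^{a\delta}$ is the open subset $\{J_Y(0)\neq0\}$ of $\Bun^a$. Let $R\subset\CO(\CU^a)$ be generated by all the moments and by the Taylor coefficients of $\Psi$ at $(\infty,\infty)$. We must show that $R=\CO(\Bun^a)$.

The ring $R$ contains the coefficients of $J_Y$ and of $J_z=P_0$. By (U3), each coefficient of $\Psi$ in $z^{-1}$ is a polynomial in $Y$ divided by a power of $J_Y(Y)$. Expanding at $Y=\infty$ shows that this polynomial has coefficients in $R$. Hence $R_0=R[J_Y(0)^{-1}]$ contains the Taylor coefficients of $\Psi(z,0)$.

The definitions of $U$ and $H$ give a Gauss decomposition
$$
\Psi(z,0)^{-1}=n_-Hn_+,\qquad U=\Psi n_-
$$
with $n_-\in N_-(\BC(z))$ and $n_+\in N(\BC(z))$. So $R_0$ contains the Taylor coefficients of $U$ and $H$. By \eqref{eq:H}, $H$ determines the ratios $P_i/P_0^{\delta_i}$, so $R_0$ contains the coefficients of all the $P_i$. Proposition \ref{prop:generators} gives $\CA^+_{a\delta}\subset R_0$.

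The function $J_Y(0)$ is a unit of $\CA_{a\delta}$, hence involves a single monomial in $c$, which is symmetric. It has bidegree $(a\delta,0)$, so it is a scalar multiple of $E_{a\delta}$ by (C3). Therefore $R_0=\CA_{a\delta}\supset\CO(\Bun^a)$.

Since $R$ is stable under translations of $Y$, we get $\CO(\Bun^a)\subset R[J_Y(y)^{-1}]$ for every $y\in\BC$. The elements $J_Y(y)$ generate the unit ideal of $R$, because $J_Y$ is monic. Thus $\CO(\Bun^a)=R$, and Proposition \ref{prop:level one} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:monopole}]
The right-hand side is the monopole formula \cite{BFN1} for the character of $\CA_{a\delta,\varpi_0}$. It is written for the grading in which $w_{ia}$ has weight $t_1t_2$ and $E_{\bn}$ has weight $(t_1t_2)^{(n_0+(\bn,\bn))/2}x^{\bn}$. The latter equals $(t_1t_2)^{(\bn,\bn)/2}t_2^{n_0}e^{\bar\bn}$. These are the geometric weights, since $z=XY$.
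\end{proof}

\section{Instantons on orbifolds}\label{sec:slices}

We deduce Theorem \ref{thm:slices} by restricting our generators to the components of the $\kappa$-fixed locus.

\subsection{Cyclic covers}

The roots $\bar\alpha_j$ with $\mu_j=0$ are linearly independent. Choose an element $u$ of the finite Weyl group which makes them all positive, and replace $\exp(2\pi i\bar\mu/\ell)$ by its conjugate $g=\exp(2\pi iu\bar\mu/\ell)$. Consider the endomorphism
$$
\iota:\ n(Y)\mapsto\operatorname{Ad}(uY^{\bar\mu})\,n(Y^\ell)
$$
of the loop group. It induces the isometric embedding of root lattices
$$
\iota(\alpha_j)=\beta_j=u\bar\alpha_j+\mu_j\delta,\qquad\iota(\delta)=\ell\delta
$$
The $\beta_j$ are positive real roots, so $\iota$ preserves $\Iw$ and $\CN$. The subgroup $\iota(\CN)$ consists of the elements satisfying $n(\zeta Y)=gn(Y)g^{-1}$, that is, of the elements fixed by $\kappa$.

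Restricting the Pl\"ucker embedding shows that $\iota$ induces a closed embedding $\CB\to\CB$. Hence the $\kappa$-fixed based maps are exactly the maps $\iota\varphi$. If $\varphi$ has colored divisor $\sum\alpha_j[w_{ja}]$, then $\iota\varphi$ has colored divisor $\sum\beta_j[w_{ja}]$. Over $Y\neq0,\infty$, the adjoint bundle of $\iota\varphi$ is the pull-back of that of $\varphi$ under $Y\mapsto Y^\ell$.

\begin{lemma}\label{lem:cover}
Pull-back under $\iota:\oZ^{\bd}\to\oZ^{\iota\bd}$ maps $\CA^+_{\iota\bd}$ onto $\CA^+_{\bd}$.
\end{lemma}

\begin{proof}
The image lies in $\CA_{\bd}$. For $\bd=\alpha_j$ it lies in $\BC[w,c]$, because the weights are non-negative. Since $\iota$ is compatible with local cosets, factorization shows that the image always lies in $\BC(w)[c]$. It is thus contained in $\CA^+_{\bd}$, and $\iota$ extends to a morphism $Z^{\bd}\to Z^{\iota\bd}$.

The image contains the $\nu_{b,k}$. It contains the $p_{i,k}$, since the $\beta_j$ are linearly independent. By Proposition \ref{prop:generators}, only the moments remain.

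By continuity, $\iota(\varphi,\fd,\fc)$ is a $\kappa$-fixed triple $(\iota\varphi,\fd',\fc')$. Its colored divisor is obtained by applying $\iota$, and its polynomial $J_Y$ is obtained by substituting $Y^\ell$, up to a power of $Y$. Hence, if $\fc=\sum_s[(z_s,y_s)]$, then $\fc'$ is the preimage of a cycle $\sum_s[(z'_s,y_s)]$.

In particular, $\fc=\varnothing$ implies $\fc'=\varnothing$. So the functions $\iota^*h_{m,\ell k}$ are compatible with the maps $\res$. By Proposition \ref{prop:generators}, they come from an element of $\CP$ of bidegree $(k\delta,m)$.

Now take $\varphi$ constant, and $\fd,\fc$ general, with $\fc$ of length at least $3$. Since $\beta_j<\ell\delta$, comparing colored divisors shows that the $z'_s$ are a permutation of the $z_s$. This permutation is constant on the connected space of labeled configurations, and commutes with relabeling. It is therefore the identity.

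So $\iota^*h_{m,\ell k}-\ell h_{m,k}$ vanishes on all such triples. As in Step 2 of Proposition \ref{prop:generators}, these are dense in the zero locus of the $\nu_{b,k'}$ in $\Spec\CP$. The difference thus lies in the ideal generated by the $\nu_{b,k'}$. By its degree, it involves only those $h_{m',k'}$ with $k'<k$. We conclude by induction on $k$.
\end{proof}

\subsection{Twists along the exceptional curve}

Let $\psi\in\oZ^{\be}$ be a based map whose colored divisor avoids $z=0$. Then $\sigma$ is a regular trivialization near the fiber $z=0$. Pull the bundle of $\psi$ back to $S$, and modify it along $L$: declare $\sigma Y^{-\bar\be}$ to be regular near $L\setminus\Sigma_X$, and $\sigma z^{-\bar\be}$ to be regular near $L\cap\Sigma_X$. Put
\begin{equation}\label{eq:twisted H}
H(z)=z^{-\bar\be}\prod_i\bar\alpha_i(P_i(z))
\end{equation}
By (Z1), $\sigma H$ trivializes the $T$-bundle along the whole of $\Sigma_X$. So the new bundle is trivial on the boundary of $S$, and we obtain a framed bundle $\CF(\psi)$ on the $(X,Y)$-plane. The construction works in families.

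The matrix $U$ of $\CF(\psi)$ is that of $\psi$, and its matrix $H$ is \eqref{eq:twisted H}. Its matrix $U'$ is regular at $z=0$, because $\sigma H$ is regular near $L\cap\Sigma_X$. The modification twists the root line $\gamma$ by $\CO(\pm(\gamma,\be)L)$, and $L^2=-1$. Therefore
\begin{equation}\label{eq:c2}
\CF(\psi)\in\Bun^a,\qquad a=e_0+\frac{(\be,\be)}2
\end{equation}

\begin{lemma}\label{lem:unique}
If $U$ and $U'$ are regular at $z=0$ for some $\CF\in\Bun^a$, then $\CF=\CF(\psi)$, where $\psi$ is the based map with generic value $U$.
\end{lemma}

\begin{proof}
Over $z\neq0$, both bundles are the one classified by $\psi$, with the same $\sigma$. The ratio of their matrices $H$ is then regular and invertible on $\BP^1\setminus0$, so it is $1$. It follows that their matrices $U'$ have the same local cosets at all $w\neq0$. They also have the same local coset at $0$, namely the trivial one. Hence the matrices $U'$ coincide, and so do the bundles.
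\end{proof}

By Proposition \ref{prop:level one}, the inclusion $\CA^+_{a\delta}\subset\CO(\Bun^a)$ gives a morphism $\pi:\Bun^a\to Z^{a\delta}$. By continuity from $V_Y$, it preserves $U$ and $J_Y$.

Away from $z=0$, the colored divisor of $\pi(\CF)$ is that of the map $\BP^1\setminus0\to\CB$ defined by $\CF$. Indeed, both define divisors in $\Bun^a\times(\BP^1\setminus0)$. They agree over $V_Y$, and neither contains a fiber, since neither meets $z=\infty$.

The bundles $\psi$ and $\CF(\psi)$ have the same jumping divisor over $Y\neq0$. So $\pi(\CF(\psi))=(\psi,\fd,\varnothing)$, with $\fd$ supported at $z=0$. In other words,
\begin{equation}\label{eq:restriction}
f(\CF(\psi))=\res(f)(\psi)\qquad\text{for all }f\in\CA^+_{a\delta}
\end{equation}

\subsection{Components of the fixed locus}

For $\bd\in\BN^I$, let $M_{\bd}$ be the family of the bundles $\CF(\iota\varphi)$, where $\varphi\in\oZ^{\bd}$ has colored divisor avoiding $0$. It is irreducible of dimension $2|\bd|$, and it is fixed pointwise by $\kappa$. Put $\lambda=\mu+\bd$, which need not be dominant.

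By \eqref{eq:c2}, the instanton number of $M_{\bd}$ is $a=(\mu,\bd)+(\bd,\bd)/2$. The rotation acts by $g$ in the trivialization $\sigma$. In the trivialization $\sigma Y^{-u\bar\bd}$, which is regular at the origin, it therefore acts by
\begin{equation}\label{eq:origin}
g\,\zeta^{u\bar\bd}=\exp(2\pi iu\bar\lambda/\ell)
\end{equation}

\begin{lemma}\label{lem:dense}
In every connected component of $(\Bun^a)^\kappa$, some $M_{\bd}$ is dense.
\end{lemma}

\begin{proof}
The fixed locus is smooth. Let $\CF$ be a general point of a component. The multiplicity $\be$ of $z=0$ in the colored divisor of $\pi(\CF)$ is then constant on the fixed locus near $\CF$.

On an analytic neighborhood of $\CF$ in $\Bun^a$, let $p$ be the sum of those $w_{ia}$ which are close to $0$. This function is holomorphic and $\kappa$-invariant, and it vanishes on the fixed locus. Hence $dp=0$ at $\CF$.

Factorization maps the neighborhood to $Z^{\be}$. If $f\in\CA^+_{\be}$ has first degree $\bn$, its pull-back satisfies $\{p,f\}=|\bn|f$ for the bracket of (C2). Thus $f(\CF)=0$ whenever $\bn\neq0$. In particular, the $\nu_{b,k}$ of the factor $Z^{\be}$ vanish. By (Z3), the local coset of $U$ at $0$ is trivial.

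So $U$ is regular at $0$, and by the symmetry so is $U'$. Lemma \ref{lem:unique} gives $\CF=\CF(\psi)$. Since $\psi$ is fixed by $\kappa$, it has the form $\iota\varphi$.
\end{proof}

\begin{lemma}\label{lem:dimension}
The component containing $M_{\bd}$ has dimension $2|\bd|$ if and only if $\lambda$ is dominant.
\end{lemma}

\begin{proof}
Its tangent space at $\CF$ is the invariant part of $H^1(\BP^2,\operatorname{ad}\CF(-1))$. The latter space has dimension $2ah^\vee$, and the other cohomology groups vanish.

Compare the holomorphic Lefschetz formula for $\CF$ with that for the trivial bundle, on which the rotation acts by $g$. The contributions at infinity agree. By \eqref{eq:origin}, the trace of $\kappa^k$ on $H^1$, for $0<k<\ell$, is therefore
$$
\sum_{\gamma>0}\frac{|1-\zeta^{k(\gamma,\bar\lambda)}|^2-|1-\zeta^{k(\gamma,\bar\mu)}|^2}{|1-\zeta^k|^2}
$$
where $\gamma$ runs over the positive roots of $G$.

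Let $b(m)=\sum_{k=1}^{\ell-1}|1-\zeta^{km}|^2/|1-\zeta^k|^2$. We have $b(m)=m(\ell-m)$ for $0\leq m\leq\ell$, and $b(m)\geq0>m(\ell-m)$ for all other integers $m$. Moreover,
$$
\sum_{\gamma>0}(\gamma,\xi)\big(\ell-(\gamma,\xi)\big)=2\ell(\rho,\xi)-h^\vee(\xi,\xi),\qquad2a=(\bar\lambda,\bar\lambda)-(\bar\mu,\bar\mu)+2\ell d_0
$$
Averaging the traces, we obtain
$$
\ell\cdot\dim=2ah^\vee+\sum_{\gamma>0}\Big(b\big((\gamma,\bar\lambda)\big)-b\big((\gamma,\bar\mu)\big)\Big)\geq2\ell\Big(h^\vee d_0+(\rho,\bar\bd)\Big)=2\ell|\bd|
$$
Equality holds exactly when $0\leq(\gamma,\bar\lambda)\leq\ell$ for all $\gamma>0$, that is, when $\lambda$ is dominant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slices}]
By Lemmas \ref{lem:dense} and \ref{lem:dimension}, the components of the fixed locus are the closures of the $M_{\bd}$ with $\lambda=\mu+\bd$ dominant. Since $G$ is simply connected, the conjugacy class \eqref{eq:origin} determines $\bar\lambda$. Then $a$ determines $d_0$. Thus $\Bun^\lambda_\mu$ is a single component, in which $M_{\bd}$ is dense.

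By Theorem \ref{thm:uhlenbeck}, $\CO(\CW^\lambda_\mu)$ is generated by the restrictions of $\CA^+_{a\delta}$ and $\CA^-_{a\delta}$ to $M_{\bd}$. By \eqref{eq:restriction} and Lemma \ref{lem:cover}, the first restricts onto $\CA^+_{\bd}$, in the coordinates $(w,c)$ of $\varphi$. By Lemma \ref{lem:unique} and the symmetry, the second restricts onto the algebra of the same kind in the coordinates given by the local cosets of $U'$.

It remains to compute these coordinates at a general point. Let $P_j$ now denote the polynomials of $\varphi$. The local coset of $U$ at $w_{ja}$ is that of $\exp(c_{ja}f_{\beta_j}/(z-w_{ja}))$, where $\beta_j=\gamma+\mu_j\delta$ and $\gamma=u\bar\alpha_j$. Since $\iota$ is an isometry, \eqref{eq:twisted H} gives
$$
\gamma(H)=z^{-(\alpha_j,\bd)}\prod_iP_i(z)^{(\alpha_j,\alpha_i)}
$$
By Lemma \ref{lem:local}, the coordinates of $U'$ are $(w,c')$, where $c'$ is given by \eqref{eq:gluing} with exponent $\mu_j+(\alpha_j,\bd)=\lambda_j$. So $\CO(\CW^\lambda_\mu)$ is generated by $\CA^+_{\bd}$ and $\CA^-_{\bd}$, and hence equals $\CA_{\bd,\lambda}$. The last assertion of the theorem follows from (C1) and (C2).
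\end{proof}

\end{document}
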